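\documentclass[11pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\providecommand{\C}{}\renewcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\h}{\mathbf{H}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\SLE}{{\rm SLE}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\one}{{\bf 1}}
\newcommand{\ep}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\uk}{\underline{\kappa}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}

\begin{document}

\title[Compactness and exceptional parameters for SLE]{Compactness of $\SLE_\kappa$ in $\kappa$ and the exceptional values of $\kappa$}
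\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the laws of whole-plane space-filling $\SLE_\kappa$, parameterized by Lebesgue measure, form a relatively compact family exactly when $\kappa$ stays in a compact subset of $(4,\infty)$. The main step is a new proof of the existence of the $\SLE_8$ curve, which uses only the Loewner equation and a Gaussian comparison and is uniform in $\kappa$ on both sides of $8$. We then drive all of the chordal Loewner chains with one Brownian motion $B$. Almost surely, $\sqrt{\kappa}B$ generates a curve for every $\kappa\in[0,4)\cup(32/3,\infty)$, and the curve depends continuously on $\kappa$. This range is sharp: the set of $\kappa$ for which there is no curve is dense in $[4,32/3]$ and has local Hausdorff dimension $\min(2-8/\kappa,\,32/\kappa-3)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
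\parindent 0pt
\setlength{\parskip}{0.2cm plus1mm minus1mm}

\section{Introduction}

The Schramm-Loewner evolution ($\SLE_\kappa$), introduced in~\cite{sch}, describes the scaling limits of interfaces in critical planar lattice models. Its chordal version in the upper half-plane $\h$ is obtained by solving
\begin{equation}\label{eqn:loewner}
\partial_t g_t(z)=\frac{2}{g_t(z)-W_t},\quad g_0(z)=z,
\end{equation}
with $W=\sqrt\kappa B$, where $B$ is a standard Brownian motion. Let $K_t$ be the set of $z\in\h$ whose solution does not survive beyond time $t$. The chain is \emph{generated by a curve} if there is a continuous $\gamma\colon[0,\infty)\to\ol\h$ such that $\h\setminus K_t$ is the unbounded component of $\h\setminus\gamma([0,t])$ for all $t$. For each fixed $\kappa$ this a.s.\ holds. Rohde and Schramm~\cite{rs} proved it for $\kappa\ne8$ by derivative estimates, and Lawler, Schramm, and Werner~\cite{lsw} obtained the case $\kappa=8$ from the uniform spanning tree.

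Ambrosio and Miller~\cite{am} gave a continuum proof for $\kappa=8$ which rests on a compactness theorem. For $\kappa>4$, let $\mu_{\kappa,T}$ be the law of $\eta|_{[0,T]}$, where $\eta$ is a whole-plane space-filling $\SLE_\kappa$ from $\infty$ to $\infty$, parameterized by Lebesgue measure, with $\eta(0)=0$. Using imaginary geometry and building on~\cite{ghm}, they showed that these laws are tight in the uniform topology for $\kappa\in[4+\nu,8)$, for each $\nu>0$ \cite[Theorem~1.1]{am}. Holden and Yuan~\cite{hy} remark that they also expect their regularity estimates to be uniform in $\kappa$ away from the degenerate values. Our first result identifies the exact range of compactness.

\begin{theorem}\label{thm:compact}
Fix $T>0$ and $S\subseteq(4,\infty)$. The family $\{\mu_{\kappa,T}:\kappa\in S\}$ is relatively compact in the weak topology associated with the uniform distance if and only if $\inf S>4$ and $\sup S<\infty$.
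\end{theorem}

We take the range $[4+\nu,8)$ from~\cite{am}. The range $\kappa\ge8$ comes from the following statement about the capacity parameterization, in which the curves are much less regular.

\begin{theorem}\label{thm:modulus}
Fix $T,\ep,\xi>0$ and a compact set $I\subseteq(0,\infty)$. There exists $\delta>0$ such that for every $\kappa\in I$, with probability at least $1-\xi$, the chain driven by $\sqrt\kappa B$ is generated on $[0,T]$ by a curve $\gamma^\kappa$ satisfying
\[|\gamma^\kappa(t)-\gamma^\kappa(s)|\le\big(\log|t-s|^{-1}\big)^{-1/4+\ep}\quad\text{whenever}\quad0<|t-s|\le\delta.\]
Moreover, $\kappa\mapsto\gamma^\kappa|_{[0,T]}$ is continuous in probability on $[0,\infty)$ with respect to the uniform distance.
\end{theorem}

The proof does not assume that $\SLE_8$ is a curve, and it uses neither discrete models nor imaginary geometry. Continuity in law was known for $\kappa<8$ \cite{ks} and continuity in probability for $\kappa\neq8$ \cite{fty}. At the single value $\kappa=8$ the modulus above is due to Kavvadias, Miller, and Schoug~\cite{kms}, who also showed that the exponent $1/4$ is optimal; see also~\cite{yuan}. Those proofs use that the curve exists and fills balls. From~\cite{kms} we borrow the idea of studying the conformal map through an independent free field, and from~\cite{yuan} the use of the forward flow of a grid of points.

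It is natural to ask for more: are the chains a.s.\ generated by curves for all $\kappa$ simultaneously, and do the curves vary continuously? Johansson Viklund, Rohde, and Wong~\cite{jvrw} proved this for $\kappa<8(2-\sqrt3)\approx2.1$ and noted that their proof also works for $\kappa>8(2+\sqrt3)\approx29.9$. Friz, Tran, and Yuan~\cite{fty} reached $\kappa<8/3$ and asked about all $\kappa\ge0$. The welding homeomorphism is known to be continuous for $\kappa\in[0,4]$ \cite{bms}, while for deterministic driving functions the existence of a curve can be lost under multiplication by a constant~\cite{lmr}. We show that the answer is negative and determine where it fails. Let $\CE$ be the random set of $\kappa\ge0$ for which the chain driven by $\sqrt\kappa B$ is not generated by a curve, and let
\[d(\kappa)=\min\Big(2-\frac8\kappa,\ \frac{32}\kappa-3\Big).\]

\begin{theorem}\label{thm:exceptional}
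The following a.s.\ hold.
\begin{enumerate}[(i)]
\item We have $\CE\subseteq(4,32/3)$, and $(t,\kappa)\mapsto\gamma^\kappa(t)$ is continuous for $t\ge0$ and $\kappa\in[0,4)\cup(32/3,\infty)$.
\item For every non-empty open interval $U\subseteq(4,32/3)$, the Hausdorff dimension of $\CE\cap U$ is $\sup_Ud$. In particular, the closure of $\CE$ is $[4,32/3]$.
\end{enumerate}
\end{theorem}

Thus $8\notin\CE$, but $\CE$ has full dimension in every neighborhood of $8$. We do not decide whether the continuity in (i) extends to the two endpoints.

Let us explain informally where the thresholds come from. To the flow of a point we attach a process $R$ which behaves like a Brownian motion with drift $\mu=4/\kappa-1/2$. To destroy the curve, $R$ has to make ever larger excursions away from $0$. Moving a distance $H$ against the drift has probability $e^{-2|\mu|H}$. On the other hand, a fall of $R$ by $H$ separates the flows whose parameters differ by $e^{-H}$, and so provides $e^H$ nearly independent attempts. For $\kappa<8$ the falls are the costly part, and the condition is $2\mu<1$. For $\kappa>8$ each climb must be paid for before the fall which follows it. The best strategy is then to double the height each time, as in the linear search problem~\cite{bn}. This loses a factor of $4$ and gives the condition $8|\mu|<1$.

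\subsection*{Outline}
Section~\ref{sec:prelim} contains background. In Section~\ref{sec:tip} we prove uniform estimates near the tip and Theorem~\ref{thm:modulus}, from which we deduce Theorem~\ref{thm:compact} in Section~\ref{sec:compact}. Sections~\ref{sec:upper} and~\ref{sec:lower} contain the upper and lower bounds in Theorem~\ref{thm:exceptional} and can be read directly after Section~\ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Loewner flow}
Dividing space by $\sqrt\kappa$ turns~\eqref{eqn:loewner} into
\[\partial_tg_t(z)=\frac a{g_t(z)-B_t},\qquad a=\frac2\kappa.\]
We use this normalization from now on and write $a$ as a superscript when needed. Let
\[\mu=2a-\tfrac12,\qquad f_t(w)=g_t^{-1}(w+B_t),\qquad\Phi(t,j)=e^{-j}|f_t'(ie^{-j})|\quad(j=0,1,2,\ldots).\]
For fixed $w\in\h$, $f^a_t(w)$ is continuous in $(t,a)$. If $\gamma(t)=\lim_{y\downarrow0}f_t(iy)$ exists and is continuous, then $\gamma$ generates the chain \cite[Theorem~4.1]{rs}. By the Koebe distortion theorem,
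\begin{equation}\label{eqn:sum}
|f_t(iy)-f_t(iy')|\le C\sum_{j\ge J}\Phi(t,j)\quad\text{for}\quad0<y,y'\le e^{-J}.
\end{equation}
The same theorem and \cite[Lemma~3.5]{jvl} show that if $|t-s|\le y^2$ and $|B_t-B_s|\le y$, then
\begin{equation}\label{eqn:time}
|f_s'(iy)|\le C|f_t'(iy)|\quad\text{and}\quad|f_s(iy)-f_t(iy)|\le Cy|f_t'(iy)|.
\end{equation}

For $z\in\h$ and $t$ less than the lifetime $T(z)$ of its flow, let $Z_t=g_t(z)-B_t$, $Y_t=\im Z_t$, and
\[u_t=\int_0^t\frac{ds}{|Z_s|^2},\qquad R_t=\log\frac{|Z_t|}{Y_t}\ge0,\qquad A_t=\int_0^te^{-2R_s}du_s.\]
The Loewner equation gives
\begin{equation}\label{eqn:Y}
Y_t=Y_0e^{-au_t},\qquad Y_t/|g_t'(z)|=Y_0e^{-2aA_t}.
\end{equation}
The last quantity is half the conformal radius of $\h\setminus K_t$ seen from $z$. For fixed $a$ and $z$, It\^o's formula gives $d\log|Z|=(a-\frac12)(du-2dA)-\re(1/Z)dB$, and the martingale part has quadratic variation $v=u-A$. Hence there is a standard Brownian motion $b$ with
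\begin{equation}\label{eqn:R}
R_t=R_0+\tfrac12A_t+b(v_t)+\mu v_t.
\end{equation}

The following lemma is a form of the grid lemma of~\cite{yuan}.

\begin{lemma}\label{lem:grid}
Suppose that $t\le1$, $r\in(0,1]$, $M\ge1+\max_{[0,1]}|B|$, and $\Phi(t,j)\ge r$. Then there is $z\in\h\cap\frac r8\Z^2$ with $|\re z|\le CM$, $\im z\le C$, and $t<T(z)$ such that
\begin{gather*}
R_t\le1,\qquad R_0\le\log(CM/r),\qquad\max_{[0,t]}R\le j+\log(CM),\\
A_t\le C\log(2/r),\qquad j+\log(cr)\le au_t\le j+C.
\end{gather*}
\end{lemma}
\begin{proof}
Let $z$ be a grid point closest to $f_t(ie^{-j})$. The Koebe theorems give $|Z_t-ie^{-j}|\le e^{-j}/2$ and $Y_t/|g_t'(z)|\ge cr$. Thus $Y_0\ge cr$, and $Y_0\le C$ since $\partial_sY_s^2\ge-2a$. As $K_1\subseteq B(0,CM)$, we have $|g_s(z)-z|\le CM$ \cite[Chapter~3]{lawler}, so $|Z_s|\le CM$ for $s\le t$. The claims follow from~\eqref{eqn:Y}.
\end{proof}

\subsection{The reverse coupling}
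Let $h$ be a free boundary Gaussian free field on $\h$, independent of $B$. It is defined modulo constants and has covariance kernel $G(z,w)=-\log|z-w|-\log|z-\ol w|$. Fix $t$, and let $F=f_t-B_t$ and $Q=2/\sqrt\kappa+\sqrt\kappa/2$. Sheffield \cite[Theorem~1.2]{she} proved that, for every $\kappa>0$ and as distributions modulo constants,
\begin{equation}\label{eqn:zipper}
h^*:=h\circ F+\tfrac2{\sqrt\kappa}\log|F|+Q\log|F'|\ \overset d=\ h+\tfrac2{\sqrt\kappa}\log|\cdot|.
\end{equation}
The proof is an It\^o calculation for the reverse Loewner flow, whose map at time $t$ has the law of $F$. It does not require the chain to be generated by a curve.

\subsection{Space-filling $\SLE_\kappa$}\label{subsec:sf}
Let $\eta$ be as in the introduction, $\uk=16/\kappa$, and $\rho=2-\uk$. We need the following facts from its construction in~\cite{ig4} and \cite[Section~1.4.1]{dms}; the stationarity in (a) is \cite[Lemma~2.3]{hs}.
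\begin{enumerate}[(a)]
\item For $\lambda>0$ and $t\in\R$, the curve $\lambda^{-1}(\eta(t+\lambda^2\cdot)-\eta(t))$ has the law of $\eta$.
\item For fixed $t$, the left and right boundaries of $\eta((-\infty,t])$ are each a whole-plane $\SLE_{\uk}(\rho)$ from $\eta(t)$ to $\infty$. The left boundaries at times $0$ and $T$ merge and then coincide, as do the right boundaries. The four arcs which precede the merging points contain $\partial\eta([0,T])$, and each of them is of the form $\eta\circ\phi$ with $\phi$ monotone and $[0,T]$-valued.
\item If $\kappa\ge8$ and $z$ is fixed, then given $\eta$ until it hits $z$, the rest of $\eta$ is a chordal $\SLE_\kappa$ from $z$ to $\infty$ in the unvisited domain.
\end{enumerate}
For chordal $\SLE_\kappa$ with $\kappa\ge8$ we have $K_t=\gamma([0,t])\cap\h$ \cite{rs,lsw}. A whole-plane $\SLE_{\uk}(\rho)$, parameterized so that it has capacity $e^t$ at time $t$, has driving function $e^{iw_t}$, where
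\begin{equation}\label{eqn:wp}
dw=\tfrac\rho2\cot(\vartheta/2)dt+\sqrt{\uk}\,dB,\qquad d\vartheta=\tfrac{\rho+2}2\cot(\vartheta/2)dt+\sqrt{\uk}\,dB.
\end{equation}
Here $\vartheta\in[0,2\pi]$ is stationary, with density proportional to $\sin(\vartheta/2)^{2(\rho+2)/\uk}$ \cite[Section~2.1]{ig4}.

\subsection*{Notation}
The constants $c,C\in(0,\infty)$ may change from line to line. They are uniform for $a$ in a compact subset of $(0,\infty)$. We write $|J|$ for the length of an interval $J$.

\section{Uniform estimates near the tip: proof of Theorem~\ref{thm:modulus}}\label{sec:tip}

Throughout this section $a$ ranges over a fixed compact subset of $(0,\infty)$ and $\ep\in(0,1/4)$. The main result is the following.

\begin{proposition}\label{prop:tip}
For each $\xi>0$ there exists $J_0$ such that for every $a$, with probability at least $1-\xi$,
\[\sum_{j\ge J}\Phi(t,j)\le J^{-1/4+\ep}\quad\text{for all}\quad t\in[0,1]\text{ and }J\ge J_0.\]
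\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:modulus}]
By scaling we may take $T=1$. On the event of Proposition~\ref{prop:tip}, \eqref{eqn:sum} shows that $f_t(iy)$ converges uniformly in $t$ to a curve $\gamma$ which generates the chain, and that $|\gamma(t)-f_t(iy)|\le C(\log y^{-1})^{-1/4+\ep}$ for small $y$. Taking $y=|t-s|^{1/3}$ in~\eqref{eqn:time} and using the H\"older continuity of $B$ gives the modulus of continuity, as $\ep$ is arbitrary. The approximation of $\gamma$ by $f_t(iy)$ is uniform in probability over $a$, and $f_t^a(iy)$ is continuous in $(t,a)$. This gives continuity in probability at each $\kappa>0$. Continuity at $\kappa=0$ is contained in \cite[Theorem~1.1]{fty}.
\end{proof}

Proposition~\ref{prop:tip} follows from two lemmas. The first says that $\Phi(t,j)\ge r$ only happens when $j$ is at most a power of $1/r$, and the second that it happens for few $j$. Let $E_r=\{\max_{[0,1]}|B|\le\log r^{-1}\}$.

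\begin{lemma}\label{lem:depth}
For all small $r$, the probability that $E_r$ occurs and $\Phi(t,j)\ge r$ for some $t\le1$ and $j\ge r^{-4-\ep}$ is at most $r^{\ep/4}$.
\end{lemma}
\begin{proof}
Let $\ell=C\log r^{-1}$. By Lemma~\ref{lem:grid}, one of $O(\ell r^{-2})$ fixed points satisfies $R_0,A_t\le\ell$, $R_t\le1$, and $v_t\ge V:=cr^{-4-\ep}$ for some $t$. Since $R\ge0$, \eqref{eqn:R} shows that $b(v)+\mu v$ stays above $-2\ell$ until the first time after $V$ at which it is at most $1$. On this event the Girsanov density with respect to driftless Brownian motion, evaluated at that time, is at most $\exp(2|\mu|\ell-\mu^2V/2)\le\exp(2\ell^2/V)\le2$. The event therefore has probability at most $C\ell/\sqrt V$. A union bound gives $C\ell^2r^{\ep/2}$.
\end{proof}

\begin{lemma}\label{lem:count}
For all small $r$, each $t\in[0,1]$, and each integer $L\le r^{-5}$,
\[\p\big[E_r,\ \Phi(t,L)\ge r,\ \#\{j\le L:\Phi(t,j)\ge r\}\ge(\log r^{-1})^8\big]\le e^{-2L}r^{20}.\]
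\end{lemma}
\begin{proof}
Call this event $E$, and write $K=(\log r^{-1})^2$ and $\Phi_j=\Phi(t,j)$. Let $\phi_0$ be a smooth probability density which is supported in $B(i,1/2)$ and radially symmetric about $i$, and let $\phi_j(z)=e^{2j}\phi_0(e^jz)$. With $h^*$ as in~\eqref{eqn:zipper}, set $X_j=(h^*,\phi_j-\phi_0)-Qj$.

{\it Step 1: Reduction to an event for $X$.} By the mean value property,
\[X_j=Q\log\frac{\Phi_j}{\Phi_0}+\frac2{\sqrt\kappa}\log\frac{|F(ie^{-j})|}{|F(i)|}+N_j,\qquad N_j=(h\circ F,\phi_j-\phi_0).\]
The Loewner equation and the Schwarz lemma give $\Phi_0\ge c$ and $\Phi_j\le\im F(ie^{-j})\le C$. On $E_r$ we have $|F|\le1/r$ on $\h\cap B(0,2)$. By the Koebe theorems, $|F(z)-F(w)|\ge c\Phi_je^j|z-w|$ on the support of $\phi_j$. Therefore, given $B$ and on $E_r$, the variable $N_j$ is a centered Gaussian with variance $\varsigma_j^2\le2\log\Phi_j^{-1}+C\log r^{-1}$. As $L\le r^{-5}$, with conditional probability at least $1/2$ we have for all $j\le L$ that
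\[|N_j|\le\varsigma_j\sqrt K\le\tfrac12(Q\varsigma_j^2+K/Q)\le Q\log\Phi_j^{-1}+CK.\]
In this case $X_j\le CK$ for all $j\le L$, and $X_j\ge-CK$ whenever $\Phi_j\ge r$. Hence $\p[E]\le2\p[E']$, where
\[E'=\Big\{\max_{j\le L}X_j\le CK,\ X_L\ge-CK,\ \#\{j\le L:X_j\ge-CK\}\ge K^4\Big\}.\]

{\it Step 2: The Gaussian estimate.} By~\eqref{eqn:zipper}, $(X_j)$ has the law of $((h,\phi_j-\phi_0)-\alpha j)$, where $\alpha=4/\sqrt\kappa+\sqrt\kappa/2\ge2\sqrt2$. Its covariance is $2\min(j,k)+O(1)$. Let $\p^*$ be the law weighted by $e^{\alpha X_L/2}$ and normalized. Since $\E[e^{\alpha X_L/2}]\le Ce^{-\alpha^2L/4}\le Ce^{-2L}$, we have
\[\p[E']\le e^{-2L+CK}\,\p^*[E'].\]
Under $\p^*$ the covariance is unchanged and $X_j$ has mean $O(1)$ for $j\le L$. Comparing with the averages of $h$ over the semicircles of radius $e^{-j}$ about $0$, we can write $X_j=S_j+\zeta_j$. Here $S$ is a centered Gaussian random walk with step variance $2$, and each $\zeta_j$ is Gaussian with bounded mean and variance. Thus $\p^*[\max_{j\le L}|\zeta_j|>K]\le(L+1)e^{-cK^2}$. If this event fails and $E'$ occurs, then $S$ visits $[-C'K,C'K]$ at least $K^4$ times before exceeding $C'K$, where $C'=C+1$. From any point of this interval, $S$ exceeds $C'K$ within $K^2$ steps with probability at least $c$. So $\p^*[E']\le e^{-cK^2}$, which gives the lemma.
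\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tip}]
For each dyadic $r\le r_0$ we apply Lemma~\ref{lem:depth}. We also apply Lemma~\ref{lem:count}, with $cr$ in place of $r$, for every $L\le r^{-5}$ and every $t$ in a grid of mesh $e^{-2L}r^6$. The probabilities of these events and of the $E_r^c$ have a sum which tends to $0$ with $r_0$, uniformly in $a$. By L\'evy's modulus of continuity, with probability tending to $1$ the oscillation of $B$ over each cell of each grid is at most $e^{-L}$.

Suppose that none of the bad events occurs. Fix $t\in[0,1]$ and a dyadic $r\le r_0$, and let $L$ be the largest $j$ with $\Phi(t,j)\ge r$, if there is one. Then $L<r^{-4-\ep}$. If $t'$ is a closest point to $t$ in the grid for $(r,L)$, then~\eqref{eqn:time} gives $\Phi(t',j)\ge c\Phi(t,j)$ for all $j\le L$. So there are at most $C(\log r^{-1})^8$ values of $j$ with $\Phi(t,j)\ge r$, and all are less than $r^{-4-\ep}$. For large $J$ it follows that
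\[\sum_{j\ge J}\Phi(t,j)\le C\sum_{\text{dyadic }r\le J^{-1/(4+\ep)}}r(\log r^{-1})^8\le J^{-1/4+\ep}.\qedhere\]
\end{proof}

\section{Compactness: proof of Theorem~\ref{thm:compact}}\label{sec:compact}

By Prokhorov's theorem and \cite[Theorem~1.1]{am}, it suffices to prove the two propositions of this section.

\subsection{Tightness for $\kappa\ge8$}

\begin{proposition}\label{prop:tight}
If $\kappa_n\in[8,\infty)$ converges to $\kappa<\infty$, then $(\mu_{\kappa_n,T})$ has a tight subsequence.
\end{proposition}
\begin{proof}
{\it Step 1: Hitting times for the chordal curve.} Here $\mu\le0$. Choose $\lambda>0$ with $e^{-2\lambda}\le a$. Applying~\eqref{eqn:R} from the last time before $t$ at which $R\le R_0+\lambda$ gives $R_t\le R_0+\lambda+au_t/2+2\max_{[0,u_t]}|b|$. As $|Z|=Y_0e^{R-au}$ and $dt=|Z|^2du$, we get
\begin{equation}\label{eqn:life}
T(z)\le|z|^2e^{2\lambda}\int_0^\infty\exp\Big(4\max_{[0,u]}|b|-au\Big)du.
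\end{equation}
So $T(z)/|z|^2$ is tight, uniformly in $z$ and $n$. In particular $K_t$ a.s.\ has positive area for $t>0$, and by the Markov property so does $K_t\setminus K_s$ for all $s<t$.

Drive the chordal chains for $\kappa_n$ and $\kappa$ by the same $B$, and denote their curves and lifetimes by $\gamma_n,T_n$ and $\gamma,T$. If $z_n\to z\in\h$, then the flow of $z_n$ for $\kappa_n$ converges to that of $z$ for $\kappa$, uniformly up to the first time that $|Z|=\ep$. Applying~\eqref{eqn:life} after that time and letting $\ep\to0$ shows that $T_n(z_n)\to T(z)$ in probability.

{\it Step 2: Mapping to the half-plane.} Let $\eta_n$ be the whole-plane curve for $\kappa_n$. Stop it when the unvisited domain $D_n$ first has conformal radius $2$ seen from $0$. Let $\psi_n\colon\h\to D_n$ be the conformal map which sends $0$ to the tip, fixes $\infty$, and is such that $w_n=\psi_n^{-1}(0)$ has imaginary part $1$. Then $|\psi_n'(w_n)|=1$. Some rational point has been visited by this time. So by Section~\ref{subsec:sf}(c) and the strong Markov property, the rest of $\eta_n$ is a time change of $\psi_n\circ\gamma_n$, with $\gamma_n$ independent of $(\psi_n,w_n)$.

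In the clock $A$, the angle $\arg Z$ is a diffusion on $(0,\pi)$ with unit diffusivity and drift $(1-2a)\cot(\cdot)$. By scale invariance, the law of $\arg w_n$ does not depend on the conformal radius at which we stop. It is therefore the invariant law, whose density is proportional to $\sin^{2-4a}$. Hence $(w_n)$ is tight in $\h$. By the Koebe distortion theorem and the Skorokhod representation theorem, we may pass to a subsequence and assume that $w_n\to w$ and $\psi_n\to\psi$ locally uniformly, where $\psi$ is conformal and all of these are independent of $B$.

{\it Step 3: The area parameterization.} By Theorem~\ref{thm:modulus}, $\gamma_n\to\gamma$ locally uniformly in probability. Choose a random $\delta>0$ such that $\gamma$ maps $[T(w)-\delta,T(w)+\delta]$ into $B(w,1/4)$. For $s\in[0,\delta/2]$, let
\[\alpha_n(s)=\int|\psi_n'(z)|^2\one\{T_n(w_n)<T_n(z)\le T_n(w_n)+s\}\,dz,\]
so that $\eta_n(\alpha_n(s))=\psi_n(\gamma_n(T_n(w_n)+s))$. Define $\alpha$ in the same way from the limiting objects. It is strictly increasing by Step~1, and continuous since each level set of $z\mapsto T(z)$ has at most one point. With probability tending to $1$ the integrands vanish outside $B(w,1/2)$. Step~1 thus shows that $\alpha_n\to\alpha$ in probability, pointwise and hence uniformly by monotonicity. So $\eta_n$ converges uniformly in probability to a continuous curve on a random interval $[0,\delta']$ with $\delta'>0$.

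Consequently, for each $\xi>0$ there is a deterministic $T'>0$ such that for all $\ep>0$,
\[\lim_{r\downarrow0}\limsup_{n\to\infty}\p\Big[\sup_{s,t\in[0,T'],\,|t-s|\le r}|\eta_n(t)-\eta_n(s)|>\ep\Big]\le\xi.\]
By scale invariance the same holds with any other value of $T'$. Since $\xi$ is arbitrary, this proves tightness.
\end{proof}

\subsection{The endpoints}

\begin{proposition}
If $\kappa_n\to\infty$ or $\kappa_n\downarrow4$, then $(\mu_{\kappa_n,T})$ is not tight.
\end{proposition}
\begin{proof}
We use the four boundary curves and arcs of Section~\ref{subsec:sf}(b).

Suppose that $\kappa\to\infty$, and fix $r,\ep>0$. In~\eqref{eqn:wp} we have $\uk\to0$ and $\E|\cot(\vartheta_0/2)|\to0$, so $w-w_0\to0$ locally uniformly in probability. A constant driving function generates a ray. By the Carath\'eodory continuity of the Loewner flow, with probability tending to $1$ each of the four curves stays within $\ep$ of a ray until it has gone a distance $10r$. Assume this and that $\eta([0,T])\subseteq B(0,r)$. The two left curves then share a crossing from $\partial B(0,r)$ to $\partial B(0,5r)$, so both left arcs lie within $C\ep$ of one line. The same is true of the right arcs. The complement of two strips has no bounded component, so $\eta([0,T])$ lies in these strips and $T\le Cr\ep$. This is false for small $\ep$. Hence $\p[\eta([0,T])\subseteq B(0,r)]\to0$ for every $r$.

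Suppose that $\kappa\downarrow4$, so that $\rho+2\downarrow0$. Let $r=\sqrt T/6$. One of the four arcs reaches distance $r$ from its starting point, since otherwise $\eta([0,T])\subseteq B(0,3r)$, which has area less than $T$. That arc contains its curve up to the capacity time $t_1=\log(r/4)$. Choose $t_0<t_1$ with $\p[|B_{t_1}-B_{t_0}|\ge10]\ge0.9$. By~\eqref{eqn:wp},
\[(\rho+2)(w_{t_1}-w_{t_0})=\rho(\vartheta_{t_1}-\vartheta_{t_0})+2\sqrt{\uk}(B_{t_1}-B_{t_0}).\]
So with probability at least $0.6$, all four curves satisfy $|w_{t_1}-w_{t_0}|\ge1/(\rho+2)$. By the Beurling estimate there is a universal $c>0$ such that $|w_t-w_s|<1$ whenever the piece of the curve between the times $s$ and $t$ has diameter at most $ce^s$. Thus, with probability at least $0.6$, there are $\lfloor1/(\rho+2)\rfloor$ non-overlapping subintervals of $[0,T]$ on each of which $\eta$ oscillates by at least $ce^{t_0}$. This rules out tightness.
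\end{proof}

\section{Uniform estimates for all $\kappa$ at once}\label{sec:upper}

The purpose of this section is to prove the following proposition, which gives Theorem~\ref{thm:exceptional}(i) and the upper bound in Theorem~\ref{thm:exceptional}(ii).

\begin{proposition}\label{prop:upper}
Fix $\sigma\in[0,1)$ and let $q=1-\sigma$. Let $I\subseteq(0,\infty)$ be a compact interval of values of $a$ on which either $\mu>q/2$ or $\mu<-q/8$. There exist $\ep>0$ and random finite families of intervals $\CC_L$ with $\E\sum_{J\in\CC_L}|J|^\sigma\le e^{-\ep L}$ such that, a.s.\ for all large integers $L$,
\[\sup_{t\le1}\Phi^a(t,L)\le e^{-\ep L}\quad\text{for every $a\in I$ not covered by $\CC_L$}.\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:exceptional}(i) and of the upper bound in (ii)]
By scaling it suffices to consider $t\le1$. We have $d(\kappa)=\min(1-2\mu,1+8\mu)$, so the hypothesis on $I$ says that $d<\sigma$ on $I$. If $a\in I$ is covered by only finitely many $\CC_L$, then its chain is generated by a curve by~\eqref{eqn:sum}. The remaining $a$ a.s.\ form a set of zero $\sigma$-dimensional Hausdorff measure. Using countably many $I$ and $\sigma$ gives the upper bound.

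If $\sigma=0$, then $\CC_L$ is a.s.\ empty for large $L$. So $f^a_t(iy)$ converges uniformly in $(t,a)\in[0,1]\times I$, and the limit is continuous. This covers $\kappa\in(0,4)\cup(32/3,\infty)$. A neighborhood of $\kappa=0$ is covered by \cite[Theorem~1.1]{fty}, which is the assertion for $\kappa\in[0,8/3)$. Finally, the two fixed values $4$ and $32/3$ are a.s.\ not in $\CE$.
\end{proof}

\subsection{Cost and largest fall}
Let $D_t=\max_{s\le s'\le t}(R_s-R_{s'})$. For times $t_0\le\cdots\le t_n$ and real numbers $\theta_1,\ldots,\theta_n$, let
\[\Sigma=\sum_{i=1}^n\Big(\theta_i(R_{t_i}-R_{t_{i-1}})-\big(\theta_i\mu+\tfrac12\theta_i^2\big)(u_{t_i}-u_{t_{i-1}})\Big).\]
Up to an error $O(A_{t_n})$, this is the logarithm of an exponential martingale, so it measures how unlikely the path of $R$ is. The next lemma bounds it by the largest fall of $R$, for many values of $a$ at once.

\begin{lemma}\label{lem:cover}
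Fix $n$ and $\Gamma\ge1$. There exists $C$ such that the following holds for each $\ep\in(0,1)$, all large $L$, and each $z\in\h$. There is a random finite family $\CC$ of intervals with $\E\sum_{J\in\CC}|J|^\sigma\le e^{-\ep L}$ such that
\[\Sigma\le qD_t+C\ep L\]
whenever $a\in I$ is not covered by $\CC$, $u_t+D_t\le\Gamma L$, $A_t\le\ep L$, $t_n\le t$, and $\max_i|\theta_i|\le\Gamma$.
\end{lemma}
\begin{proof}
{\it Step 1: Nearby parameters.} Let $C_1=2\max I+1$. Suppose that $a,t$ are as in the statement and that $a'\in I$ satisfies $|a'-a|\le e^{-D_t-C_1\ep L}$. Let $\wt Z,\wt R,\ldots$ be the quantities for $a'$, and let $m=|\wt Z-Z|/|Z|$. Solving the linear equation for $\wt Z-Z$ gives
\[\wt Z_s-Z_s=(a'-a)\int_0^s\exp\Big(-\int_r^s\frac a{Z\wt Z}\Big)\frac{dr}{\wt Z_r}.\]
Suppose that $m\le L^{-2}$ on $[0,s]$, where $s\le t$. Then replacing $Z\wt Z$ by $Z^2$ changes the exponent by $O(L^{-2}u_s)=o(1)$. By~\eqref{eqn:Y}, the exponential therefore has modulus at most $C|g_s'(z)/g_r'(z)|\le C(Y_s/Y_r)e^{2a\ep L}$. Hence
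\[m_s\le C|a'-a|e^{2a\ep L}\int_0^se^{R_r-R_s}du_r\le CLe^{-\ep L}<L^{-2}.\]
By continuity, $m\le L^{-2}$ on all of $[0,t]$. It follows that $|\wt u-u|\le1$, $|\wt R-R|\le1$, and $\wt A\le CA$ on $[0,t]$. In particular $\Sigma\le\wt\Sigma+C$.

{\it Step 2: A fixed parameter.} For fixed $a'$, let $b$ be as in~\eqref{eqn:R}. Let $\Xi^{a'}$ be the supremum of
\[\sum_{i=1}^n\Big(\theta_i(b(v_i)-b(v_{i-1}))-\tfrac12\theta_i^2(v_i-v_{i-1})\Big)\]
over $0\le v_0\le\cdots\le v_n\le\Gamma L+1$ and $|\theta_i|\le\Gamma$. By~\eqref{eqn:R}, $\wt\Sigma\le\Xi^{a'}+C\wt A_t$. Round the $v_i$ to integers and the $\theta_i$ to multiples of $1/L$. This leaves at most $L^C$ sums, each of which exceeds $x$ with probability at most $e^{-x}$. The rounding error is at most $C(1+\omega)$, where $\omega$ is the largest oscillation of $b$ over a unit interval in the relevant range. It exceeds $\ep L$ with probability at most $e^{-c\ep^2L^2}$. So for $0\le x\le(\Gamma+C_1+3)L$ and large $L$,
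\[\p[\Xi^{a'}>x+\ep L]\le L^Ce^{-x}.\]

{\it Step 3: The covering.} For each integer $k\in[0,\Gamma L+1]$, take a grid in $I$ of mesh $\ell_k=e^{-k-C_1\ep L}$. Put $[a'-\ell_k,a'+\ell_k]$ in $\CC$ if $a'$ is in this grid and $\Xi^{a'}>qk+(C_1+3)\ep L$. Then
\[\E\sum_{J\in\CC}|J|^\sigma\le\sum_kC\ell_k^{-q}L^Ce^{-qk-(C_1+2)\ep L}\le e^{-\ep L}.\]
If $a$ is not covered, apply Steps~1 and~2 to a closest point $a'$ of the grid with $k=\lceil D_t\rceil$.
\end{proof}

The following deterministic lemma is a version of the optimality of doubling in linear search~\cite{bn}. Let $U_k(s)$ be the maximum of $\sum_{i=1}^k(R_{t_{2i}}-R_{t_{2i-1}})$ over $0\le t_1\le\cdots\le t_{2k}\le s$.

\begin{lemma}\label{lem:doubling}
For each $p>1/4$ there exist $k$ and $C$ such that the following holds. If $R\colon[0,t]\to[0,\infty)$ is continuous, $R_0\le\lambda$, and $pU_k(s)\le D_s+\lambda$ for all $s\le t$, then $\max R\le C\lambda$.
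\end{lemma}
\begin{proof}
Choose $j$ with $p(4p)^j\ge2$ and let $k=2j+1$. For $x\in[0,\max R]$, let $\tau_x$ be the first time that $R\ge x$. We show by induction on $i\le j$ that
\begin{equation}\label{eqn:induct}
U_{2i+1}(\tau_x)\ge(4p)^ix-C_i\lambda\quad\text{for all}\quad x\in[0,\max R].
\end{equation}
This is clear if $i=0$ or $x\le R_0$. Assume it for $i<j$, and let $x>R_0$. Write $\beta=(4p)^i$, $U=U_{2i+3}(\tau_x)$, and $y=D_{\tau_x}\le x$. Choose $s\le s'\le\tau_x$ with $R_s-R_{s'}=y$. As $R\ge0$, we have $\tau_y\le s$. The increments of $R$ over $[\tau_y,s]$ and $[s',\tau_x]$ add up to $x+y-R_{\tau_y}\ge x-\lambda$. Since also $y\ge pU-\lambda$,
\[U\ge U_{2i+1}(\tau_y)+x-\lambda\ge\beta pU+x-C\lambda.\]
Now $1-\beta p\le1/(4\beta p)$ and $U\ge0$, so $U\ge4p\beta(x-C\lambda)$. This proves~\eqref{eqn:induct}. For $x=\max R$ we get $2x-C\lambda\le pU_k(\tau_x)\le x+\lambda$.
\end{proof}

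\subsection{Proof of Proposition~\ref{prop:upper}}
Let $\ep>0$ be small. None of the constants below depends on $\ep$. We may assume that $1+\max_{[0,1]}|B|\le L$, which a.s.\ holds for large $L$. If $\Phi^a(t,L)>e^{-\ep L}$, then by Lemma~\ref{lem:grid} one of at most $e^{3\ep L}$ fixed points $z$ satisfies
\begin{equation}\label{eqn:bad}
R_t\le1,\qquad R_0,A_t\le C_0\ep L,\qquad u_t\ge cL,\qquad u_t+D_t\le\Gamma L.
\end{equation}
We may take $C_0\ge4$ and $\Gamma\ge1+2\max_I|\mu|$. Apply Lemma~\ref{lem:cover} to each of these points, with $C_0\ep$ in place of $\ep$ and with $n$ as required below. Let $\CC_L$ be the union of the resulting families. It remains to show that~\eqref{eqn:bad} is impossible if $a$ is not covered by $\CC_L$.

Suppose that $\mu>q/2$ on $I$. Split $[0,t]$ at a time where $R$ attains its maximum $H\ge D_t$. Take $\theta_1=q/2-\mu$ and $\theta_2=-q/2-\mu$. Then
\[\Sigma=qH+(\mu-\tfrac q2)R_0-(\mu+\tfrac q2)R_t+\tfrac12(\mu^2-\tfrac{q^2}4)u_t\ge qD_t+cL-C.\]
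This contradicts Lemma~\ref{lem:cover} if $\ep$ is small.

Suppose that $\mu<-q/8$ on $I$. Let $p=\min_I2|\mu|/q>1/4$, and take $k$ from Lemma~\ref{lem:doubling}. If every $\theta_i$ is $0$ or $2|\mu|$, then the terms in $\Sigma$ involving $u$ vanish. Applying Lemma~\ref{lem:cover} at each time $s\le t$ thus gives $pU_k(s)\le D_s+C\ep L$. By Lemma~\ref{lem:doubling}, $D_t\le\max_{[0,t]}R\le C\ep L$. Finally, take $\theta=|\mu|$ on all of $[0,t]$ to get
\[|\mu|(R_t-R_0)+\tfrac12\mu^2u_t\le qD_t+C\ep L\le C'\ep L.\]
This contradicts~\eqref{eqn:bad} if $\ep$ is small.\qed

\section{Exceptional values: completion of the proof of Theorem~\ref{thm:exceptional}}\label{sec:lower}

The lower bound in Theorem~\ref{thm:exceptional}(ii) follows by applying the next proposition to countably many $\kappa_0$, $\sigma$, and $J$. We prove it by the second moment and energy method, as used for exceptional times of dynamical percolation in~\cite{ss}.

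\begin{proposition}\label{prop:lower}
Fix $\kappa_0\in(4,32/3)\setminus\{8\}$ and $\sigma\in(0,d(\kappa_0))$. Let $J$ be a sufficiently short compact interval centered at $a_0=2/\kappa_0$. Then the set of $a\in J$ whose chain is not generated by a curve a.s.\ has Hausdorff dimension at least $\sigma$.
\end{proposition}

Let $\mu_0=2a_0-1/2$, $\nu=|\mu_0|$, and $q_0=1-d(\kappa_0)$. Thus $q_0=2\nu$ if $\kappa_0<8$ and $q_0=8\nu$ if $\kappa_0>8$. In both cases $\varrho:=(a_0-\nu)/3>0$. Fix a small $\ep>0$ with $\delta:=\nu\ep/6\le\varrho$, and assume that $|a-a_0|+|\mu-\mu_0|\le\delta/2$ on $J$. In expressions of the form $C\ep$, the constant depends only on $\kappa_0$.

We now follow the boundary point $1$. Let $X=g_t(1)-B_t$ and index all processes by the clock $u=\int_0^tX^{-2}ds$, so that $g_t'(1)=e^{-au}$. In this section we set
\[R_u=\log\frac X{g_t'(1)}=\log X_u+au.\]
For fixed $a$, It\^o's formula gives $R_u=\beta_u+\mu u$, where $\beta$ is a standard Brownian motion.

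Let $X'>X$ be a second flow, with parameter $a'\ge a$ and starting point $x'\ge1$. We index it by the clock of $X$, and let $m=X'/X-1$ and $V=R+\log m$. Since $B$ cancels in $X'-X=e^{V-au}$, direct differentiation gives
\begin{equation}\label{eqn:V}
\frac{dV}{du}=\frac{am}{1+m}+\frac{a'-a}{m(1+m)}.
\end{equation}

\subsection{A path which destroys the curve}
Let $z_0=0$. If $\kappa_0>8$, let $z_k=2^k$ for $k\ge1$. If $\kappa_0<8$, let $z_1=2$ and $z_{k+1}=\exp(z_k^3)$. The sawtooth $u\mapsto\nu\,\dist(u,\{z_0,z_1,\ldots\})$ has its $k$th peak at $p_k=(z_{k-1}+z_k)/2$, with height $H_k=\nu(z_k-z_{k-1})/2\ge\nu z_k/4$. We modify it in two steps for each $k\ge1$.
\begin{itemize}
\item On the \emph{window} $\{|u-z_k|\le\ep z_k\}$, replace it by the constant $\nu\ep z_k=6\delta z_k$.
\item On the \emph{notch} $\{|u-z_k|\le\delta z_k/8\}$, go linearly down to $-6\delta z_k$ at $z_k$ and then linearly back up.
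\end{itemize}
Call the result $\varphi$. Then $|\varphi'|\le96$, and the notches cover at most $\delta u$ of $[0,u]$. Moreover, for $v$ outside the notches,
\begin{equation}\label{eqn:phi}
\varphi(v)\ge3\delta v\quad\text{and}\quad\varphi(u)-\varphi(v)\le\nu(u-v)\quad\text{for all }u\ge v.
\end{equation}
Given a constant $C_0$, we say that $a$ \emph{follows $\varphi$ up to $n$} if its clock reaches $n$ and $|R_u-\varphi(u)|\le\delta u+C_0$ for $u\le n$. In this case $\log X_u\le C_0-\varrho u$ for $u\le n$. So the clock reaches $n$ before the deterministic time $T_0=e^{2C_0}/(2\varrho)$.

\begin{lemma}\label{lem:nocurve}
If $a\in J$ follows $\varphi$ up to every $n$, then its chain is not generated by a curve.
\end{lemma}
\begin{proof}
The process $X$ hits $0$ at a time $T\le T_0$, which corresponds to $u=\infty$. Take $a'=a$, and take $x'>1$ so close to $1$ that $V_0=\log(x'-1)$ satisfies $e^{V_0+1+C_0}<\delta$. By~\eqref{eqn:V}, $dV/du\le\min(1,m)$. As long as $V_u\le V_0+\delta u+1$, \eqref{eqn:phi} gives $m_u\le e^{V_0+1+C_0-\delta u}$ outside the notches, and integrating gives $V_u<V_0+\delta u+1$. So these bounds hold for all $u$. In particular, $X'\to0$ along a sequence of times increasing to $T$.

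Suppose that $\gamma$ generates the chain. Since the hulls are strictly increasing, $\gamma(t)$ lies in the closure of $K_t$. Hence $\gamma([0,T))$ avoids $[1,\infty)$. By Schwarz reflection and the Koebe $1/4$ theorem, $\min(1,\dist(1,\gamma([0,t])))\le4e^R$ for $t<T$. As $R_{z_k}\to-\infty$, it follows that $\gamma(T)=1$. Therefore $\gamma([0,T])$ avoids $[x',\infty)$. The maps $g_t$, $t<T$, then extend univalently to a fixed neighborhood of $[x',\infty]$ in the sphere, on which they omit the value $B_t$. By the normalization at $\infty$ and the Koebe theorems, $X'=g_t(x')-B_t$ is bounded away from $0$. This is a contradiction.
\end{proof}

\subsection{Separation of parameters}
Say that $v\in[1,n]$ is \emph{$s$-separating up to $n$} for $a$ if
\begin{align}
\min_{[v_0,v_0+1]}R-R_v&\ge s+\ep s/2\quad\text{for some }v_0\in[0,v-1],\label{eqn:sep1}\\
\log X_u-\log X_v&\le\ep s/4-\varrho(u-v)\quad\text{for all }u\in[v,n].\label{eqn:sep2}
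\end{align}

\begin{lemma}\label{lem:sep}
The following holds for all large $s$. Suppose that $a,a'\in J$, $a'\ge a+e^{-s}$, and $v$ is $s$-separating up to $n$ for $a$. When the clock of $a$ reaches $n$, the clock of $a'$ is at most $v+1$.
\end{lemma}
\begin{proof}
Take $x'=1$ in~\eqref{eqn:V}, and note that $V$ is increasing. Let $R_*=\min_{[v_0,v_0+1]}R$. If $m\ge1$ somewhere in $[v_0,v_0+1]$, then $V_v\ge R_*$. Otherwise $de^V/du\ge(a'-a)e^{R_*}/2$ on that interval. In both cases~\eqref{eqn:sep1} gives $m_v=e^{V_v-R_v}\ge e^{\ep s/2}/2$.

By~\eqref{eqn:V}, the derivative of $\log(X'-X)$ is at least $-1/m$. As long as $\int_v^um^{-1}\le1$, \eqref{eqn:sep2} therefore gives $m_u\ge\frac12e^{\ep s/4-1+\varrho(u-v)}$. For large $s$ this in turn implies that $\int_v^um^{-1}<1$. Hence $\int_v^nm^{-1}\le1$. The clock of $a'$ is $\int_0^n(1+m)^{-2}du\le v+1$.
\end{proof}

Let $\theta=\varphi'-\mu_0$ and
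\[\Lambda(u)=\frac12\int_0^u\theta^2,\qquad M^a_u=\exp\Big(\int_0^u\theta\,d\beta-\Lambda(u)\Big).\]
Outside the windows, $\theta$ vanishes where $\varphi$ moves in the direction of $\mu_0$, and $|\theta|=2\nu$ where it moves in the other direction. Therefore
\begin{equation}\label{eqn:cost}
\Lambda((1+\ep)z_k)\le(\nu^2+C\ep)z_k.
\end{equation}

\begin{lemma}\label{lem:good}
There exist $s_0$, $C_0$, and deterministic times $\ol u(s)$ for integers $s\ge s_0$, with
\begin{equation}\label{eqn:ubar}
\Lambda(\ol u(s)+1)\le(q_0+C\ep)s,
\end{equation}
such that the following is true. Let $G^a_n$ be the event that
\begin{enumerate}[(i)]
\item $a$ follows $\varphi$ up to $n$;
\item $\log M_u^a\le(1+\ep)\Lambda(u)+C_0$ for all $u\le n$;
\item for each $s\ge s_0$ with $\ol u(s)\le n$, some $v\le\ol u(s)$ is $s$-separating up to $n$.
\end{enumerate}
Then $\E[M^a_n\one_{G^a_n}]\ge1/2$ for all $a\in J$ and all $n$.
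\end{lemma}
\begin{proof}
Under the law weighted by $M^a_n$, we have
\[R_u=\varphi(u)+(\mu-\mu_0)u+\wt\beta_u\quad\text{for}\quad u\le n,\]
where $\wt\beta$ is a standard Brownian motion. We extend $\wt\beta$, and with it $R$ and $X$, to all $u\ge0$. Note that $\log M^a_u=\int_0^u\theta\,d\wt\beta+\Lambda(u)$ and that the integral is a Brownian motion at time $2\Lambda(u)$. So (i) and (ii) both hold with probability at least $3/4$ if $C_0$ is large.

For (iii) it suffices to find, for each large $s$, a stopping time $v\le\ol u(s)$ outside the notches for which~\eqref{eqn:sep1} fails with probability at most $e^{-cs}$. Indeed, by~\eqref{eqn:phi},
\[\log X_u-\log X_v\le-2\varrho(u-v)+\wt\beta_u-\wt\beta_v\quad\text{for}\quad u\ge v.\]
So~\eqref{eqn:sep2} also fails with probability at most $e^{-cs}$, and we can sum over $s\ge s_0$.

{\it Step 1: Using a descent of $\varphi$.} Suppose that $s\le(1-5\ep)H_k$. Let $v=\ol u(s)=p_k+(1+\ep)s/\nu$ and $v_0=p_k-1$. Since $z_k\le4H_k/\nu$, we have $v\le(1-\ep)z_k$. Thus $\min_{[v_0,v_0+1]}\varphi-\varphi(v)=(1+\ep)s-\nu$. The term $(\mu-\mu_0)u$ changes by at most $\ep s/6+1$ over $[v_0,v]$. The oscillation of $\wt\beta$ there is at most $\ep s/4$, except with probability $e^{-cs}$. This gives~\eqref{eqn:sep1}.

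If $\kappa_0>8$, we use the smallest such $k$. Then $H_{k-1}=\nu z_k/8$ is less than $s/(1-5\ep)$. By~\eqref{eqn:cost}, $\Lambda(v+1)\le(8\nu+C\ep)s$, which is~\eqref{eqn:ubar}.

If $\kappa_0<8$, we use this choice for $z_{k-1}/\ep\le s\le(1-5\ep)H_k$. As $\theta=0$ on the ascents,
\[\Lambda(v+1)\le Cz_{k-1}+2\nu(1+\ep)s+C\le(2\nu+C\ep)s.\]

{\it Step 2: Using a fluctuation.} It remains to treat $\kappa_0<8$ and $(1-5\ep)H_k<s<z_k/\ep$. Let $\ol u(s)=p_{k+1}-1$. Let $v$ be the first even integer in $[2z_k+2,\ol u(s)]$ with $\min_{[v-2,v-1]}\wt\beta-\wt\beta_v\ge2s$, and let $v=\ol u(s)$ if there is none. If such an integer exists, then~\eqref{eqn:sep1} holds. There are at least $\exp(z_k^3)/8$ independent trials, each with success probability at least $e^{-Cs^2}$. As $s<z_k/\ep$, the probability that they all fail is at most $e^{-s}$ for large $k$. Finally, $\theta=0$ on $[(1+\ep)z_k,p_{k+1}]$, and $z_k=(2+o(1))H_k/\nu\le(2+C\ep)s/\nu$. So~\eqref{eqn:cost} gives~\eqref{eqn:ubar}.
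\end{proof}

\subsection{Proof of Proposition~\ref{prop:lower}}
Let $w_n(a)=M^a_n\one_{G_n^a}$. We first show that, uniformly in $n$ and in $a<a'$ in $J$,
\begin{equation}\label{eqn:two}
\E[w_n(a)w_n(a')]\le C_\ep(a'-a)^{-q_0-C\ep}.
\end{equation}
Let $\tau$ be the stopping time for $B$ at which the clock of $a$ reaches $n$, and let $u'$ be the clock of $a'$ at time $\tau$. Since $X'\ge X$, we have $u'\le n$. The variable $w_n(a)$ is determined by $B|_{[0,\tau]}$. By optional stopping and Lemma~\ref{lem:good}(ii) for $a'$,
\[\E\big[w_n(a')\,\big|\,B|_{[0,\tau]}\big]\le M^{a'}_{u'}\one\{\log M^{a'}_{u'}\le(1+\ep)\Lambda(u')+C_0\}\le e^{(1+\ep)\Lambda(u')+C_0}.\]
Let $s$ be the smallest integer at least $s_0$ with $e^{-s}\le a'-a$. On $G_n^a$ we have $u'\le\ol u(s)+1$: this follows from Lemma~\ref{lem:sep} if $\ol u(s)\le n$, and from $u'\le n$ otherwise. Combining~\eqref{eqn:ubar} with $\E[w_n(a)]\le1$ proves~\eqref{eqn:two}.

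Choose $\ep$ so small that $\sigma+q_0+C\ep<1$. Consider the random measures $w_n(a)\,da$ on $J$. Their expected masses are at least $|J|/2$ by Lemma~\ref{lem:good}. By~\eqref{eqn:two}, their $\sigma$-energies
\[\iint|a-a'|^{-\sigma}w_n(a)w_n(a')\,da\,da'\]
have bounded expectation, and hence their masses have bounded second moment. By the Paley-Zygmund and Markov inequalities there is $p>0$ such that, for each $n$, with probability at least $p$ the mass is at least $|J|/4$ and the energy is at most $1/p$. Let $\mathcal A$ be the event that this holds for infinitely many $n$. Then $\p[\mathcal A]\ge p$, and $\mathcal A$ is determined by $B|_{[0,T_0]}$.

On $\mathcal A$, a subsequence of the measures converges weakly to a non-zero measure with finite $\sigma$-energy. For each $n$, the set of $a\in J$ which follow $\varphi$ up to $n$ is closed. Indeed, the corresponding flows are bounded and bounded away from $0$ on the relevant time intervals, so they and their clocks depend continuously on $a$. These sets decrease with $n$, so the limiting measure is supported on their intersection. By Lemma~\ref{lem:nocurve} and Frostman's energy criterion, the conclusion of the proposition holds on $\mathcal A$.

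Finally, replacing $B_t$ by $2^jB_{4^{-j}t}$ only rescales the chains, so it does not change the exceptional set. The event that $\mathcal A$ occurs for infinitely many of these rescalings, $j\ge1$, has probability at least $p$. By Blumenthal's $0$-$1$ law it has probability $1$.\qed

\end{document}
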